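\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\Od}{\Omega^\delta}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\diam}{diam}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\title{From SLE(3) to SLE(6):\\ Ising interfaces beyond the critical window}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spin interface of the square-lattice Ising model above the critical temperature converges to SLE(6) whenever the ratio of the correlation length to the size of the domain tends to zero, however slowly. In particular, massive SLE(3) tends to SLE(6) as the mass tends to infinity on the high-temperature side. This answers a question of Makarov and Smirnov.
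\end{abstract}

\section{Introduction}

At the critical temperature, the spin interface of the planar Ising model converges to $\SLE_3$ \cite{CDHKS}. K.~Izyurov \cite{Izy} extended this theorem to several interfaces in finitely connected domains. Above the critical temperature, the spins decorrelate beyond a finite correlation length, and at larger scales they should look like critical percolation. For the loop $O(1)$ model on the hexagonal lattice, S.~Smirnov \cite[Conjecture~3]{Smi06} conjectured that the limit is then $\SLE_6$.

The two regimes meet in the critical window, where the correlation length is comparable to the size of the domain. The limits of the interface in this window are called \emph{massive} $\SLE_3$. N.~Makarov and S.~Smirnov \cite[Section~4]{MS} asked whether massive $\SLE_3$ tends to $\SLE_6$ as the mass grows; see also the open problems in \cite{Che}. A positive answer exhibits a renormalization flow from one conformally invariant law to another. It cannot be obtained from a theorem at fixed temperature, because the correlation length, measured in lattice steps, is sent to infinity first. In this paper we prove a convergence theorem that is uniform up to the critical window, and thereby answer the question.

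\subsection{Statements of the main results}

Place spins $\pm1$ at the vertices of $\delta\ZZ^2$, and give a configuration the weight $x^{n}$, where $n$ is the number of edges joining opposite spins. The critical value is $x_c=\sqrt2-1$, and $x\in(x_c,1]$ is the high-temperature phase. Where four contour edges meet, we resolve the ambiguity by a fair coin. Equivalently, we put an independent fair sign at the centre of each face and join it to the four corners. This gives a triangulation $\T$, whose vertices we call \emph{sites}. The interfaces are disjoint simple curves on the trivalent dual graph $G$.

Let $\Od$ be a domain bounded by a simple cycle of $\T$, with two marked boundary edges $a^\delta,b^\delta$. Fix the signs to be $+$ on the left boundary arc and $-$ on the right one, and let $\gamma^\delta$ be the interface from $a^\delta$ to $b^\delta$. Assume that the domains are uniformly bounded and that $(\Od,a^\delta,b^\delta)\to(\Omega,a,b)$ in the Carath\'eodory sense, with $a\ne b$. Choose a convergent sequence of conformal maps $\varphi^\delta$ from $\Od$ to the unit disc that send $a^\delta,b^\delta$ to $-1,1$. Curves are compared in the uniform distance up to reparametrization.

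\begin{theorem}\label{thm:main}
Suppose that $x=x(\delta)\in(x_c,1]$ satisfies
\begin{equation}\label{eq:regime}
(x-x_c)/\delta\to\infty\qquad\text{as }\delta\to0 .
\end{equation}
Then $\varphi^\delta(\gamma^\delta)$ converges in law to chordal $\SLE_6$.
\end{theorem}

Condition \eqref{eq:regime} says exactly that $x$ is outside the critical window. Inside the window, the limits are absolutely continuous with respect to $\SLE_3$; see Y.~Feng \cite{Fen1}.

\begin{corollary}\label{cor:massive}
For $m>0$, the laws of $\varphi^\delta(\gamma^\delta)$ with $x=x_c+m\delta$ are tight. Let $P_m$ be any subsequential limit as $\delta\to0$. Then $P_m$ converges to $\SLE_6$ as $m\to\infty$.
\end{corollary}

Most of the work goes into the following form of Cardy's formula.

\begin{theorem}\label{thm:cardy}
Assume \eqref{eq:regime} and consider the Gibbs measure in the whole plane. Let $\Omega$ be a Jordan domain with boundary points $y_1,y_2,y_3,y_4$ in cyclic order. Let $F$ map $\Omega$ conformally onto an equilateral triangle, sending $y_1,y_2,y_3$ to its vertices. The probability that a $+$ path crosses $\Omega$ from $(y_1y_2)$ to $(y_3y_4)$ converges to $|F(y_4)-F(y_3)|/|F(y_1)-F(y_3)|$.
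\end{theorem}

\subsection{Remarks on the proof and related results}

Given the Fortuin--Kasteleyn (FK) clusters, the spins are independent fair signs on the clusters. This is the divide-and-colour description used in \cite{BCM}. It makes available the colour switching of \cite{ADA,Smi01}, which we use in a loop form close to that of \cite{KhS}. On the triangular lattice, colour switching gives the Cauchy--Riemann equations directly. On the graph of clusters, it relates the displacement along a curve to a second additive quantity, which has no evident geometric meaning. We derive an $L^2$ bound for this quantity and deduce that it is asymptotically linear in the displacement.

Near $x_c$, a box of the size of the correlation length contains an unbounded number of clusters, and the direct $L^2$ bound degenerates. We therefore cut the plane into cells along chains of touching clusters, and average inside each cell. Lemma~\ref{lem:cell} bounds the averages in terms of the number of entrances to the cell, whatever the graph inside it. This is what makes the proof uniform in $x$.

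The passage from holomorphicity to Cardy's formula follows \cite{Smi01,Bef}, and the passage to $\SLE_6$ uses \cite{KS}. The four-arm bound adapts the argument of C.~Garban \cite{Gar}; see also \cite{BN}. The crossing estimates that we import are listed in Theorem~\ref{thm:known}. One of them comes from the recent preprint \cite{CW}; it is not needed when $x$ stays away from $x_c$.

A heuristic derivation of Cardy's formula at high temperature is given in \cite{Fen2}. Proofs of Cardy's formula for Voronoi percolation and for bond percolation on $\ZZ^2$ have recently been announced \cite{OA1,OA2}. We do not use these works, and we have not compared their methods with ours.

\section{Colour switching and the conjugate increments}

\subsection{Notation and a priori estimates}

Until Section~\ref{sec:sle} we work in the whole plane. Given the spins, open each edge of $\delta\ZZ^2$ joining equal spins with probability $1-x$. All other edges of $\T$ are closed. The resulting configuration $\eta$ is the FK model with parameter $1-x$. The word \emph{cluster} always refers to $\eta$; for spins we speak of \emph{components}. Let $G_\eta$ be $G$ without the edges dual to open edges. Its faces are the clusters.

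Fix a small constant $\epsilon_0$ and put
\[
\lambda:=4\delta\lceil\epsilon_0/(x-x_c)\rceil .
\]
Then \eqref{eq:regime} means that $\lambda\to0$. Constants $c,C$ do not depend on $x$ or $\delta$. For a square $b$, we write $kb$ for the concentric square that is $k$ times larger. We ignore rounding to the lattice.

\begin{theorem}[known estimates]\label{thm:known}\
\begin{itemize}
\item[(a)] A rectangle with bounded aspect ratio and sides at least $C\delta$ is crossed by a $+$ path with probability at least $c$.
\item[(b)] Two sites at distance $r$ are in the same cluster with probability at most $e^{-cr/\lambda}$.
\item[(c)] Let $x-x_c$ be small. A discrete topological rectangle with diameter at most $2\lambda$ and bounded discrete extremal length has an open crossing with probability at least $c$, for all boundary conditions. At $x=x_c$ this holds at every scale.
\end{itemize}
\end{theorem}

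Part (a) is \cite[Theorem~1 and Comment~1]{KT}: the measure is symmetric and positively associated, and squares are crossed with probability $\frac12$. Part (b) follows from the classical formula for the correlation length; see \cite{BD}. Part (c) is the strong crossing estimate of \cite{CDH} at $x_c$, extended below the correlation length in \cite{CW}. By duality and monotonicity, dual crossings satisfy the same lower bound at every scale for all $x\geq x_c$.

We shall often use the following consequence of monotonicity in the boundary conditions.
\begin{itemize}
\item[(M)] Let $U'\subset U$ be finite sets of sites. Condition on all spins outside $U'$, and suppose that those in $U$ adjacent to $U'$ are $+$. Then the law on $U'$ dominates its law in the model on $U$ with $-$ boundary conditions.
\end{itemize}
For a square $b$ of side $r$, let $N(b)$ be the maximal number of edge-disjoint interface segments that meet $10b$ and have diameter at least $r/10$.

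\begin{lemma}\label{lem:apriori}\
\begin{itemize}
\item[(i)] Let $\lambda\le r\le R$. A cluster joins $B(y,r)$ to $\pa B(y,2r)$ with probability at most $Ce^{-cr/\lambda}$. If $\diam A\le R$, conditioning on the configuration at distance more than $r$ from $A$ changes the law in $A$ by at most $C(R/\lambda)^2e^{-cr/\lambda}$ in total variation.
\item[(ii)] A rectangle with sides comparable to $r\ge C\delta$ is crossed by a $+$ path with probability at least $c$, whatever the spins at distance more than $r$ from it.
\item[(iii)] The variables $N(b)$ have uniformly exponential tails.
\item[(iv)] So does the minimal number of closed edges on a path crossing a $\frac32\lambda\times\frac12\lambda$ rectangle lengthwise.
\end{itemize}
\end{lemma}

\begin{proof}
If $x$ is bounded away from $x_c$, then $\lambda\le C\delta$, and the steps that use (c) at scale $\lambda$ are unnecessary.

(i) Let $u(y)$ be the probability that a cluster joins $B(0,\lambda)$ to $B(y,\lambda)$. By FKG and the open circuits provided by (c), $u(ny)\ge(cu(y))^n$. Letting $n\to\infty$ and using (b), we get $u(y)\le Ce^{-c|y|/\lambda}$. This proves the first claim. It persists with wired boundary conditions on $\pa B(y,2r)$. Indeed, given the configuration in $B(y,3r/2)$, a dual circuit surrounds this disc with probability at least $c$, and inside the outermost such circuit the measure is free. Finally, spin boundary conditions induce the wired FK measure conditioned on a decreasing event. Couple two such measures below the wired one, and explore the boundary cluster of the latter. Away from that cluster the two configurations can be taken equal.

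(ii) For $r\ge C\lambda$, use (a) and (i). For smaller $r$, by (c), with probability at least $c$ there is an open crossing surrounded by a dual circuit. Its sign is fair.

(iii) Explore one by one the $+$ components of an annulus that touch its inner boundary. The explored set is bordered by $-$ spins. By (M) and (ii), each further crossing component occurs with conditional probability at most $1-c$. Now cover $10b$ by boundedly many small discs.

(iv) By Menger's theorem, this number is the maximal number of edge-disjoint dual crossings between the long sides. Reveal them from left to right. After each one, (c) gives probability at least $c$ to an open path from it to the right side, and then there is no further one.
\end{proof}

By (ii), an interface crosses an annulus with radii $r<R$ with probability at most $C(r/R)^c$. We call this the one-arm bound. In particular, all interfaces are finite loops.

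\subsection{An orthogonality relation}

Let $H$ be a finite plane graph with degrees at most three, and let $\omega$ be a uniform even subgraph. It is a disjoint union of cycles, and it is obtained by giving independent fair signs to the faces of $H$.

Let $t$ be a vertex of degree three on a cycle $\gamma$. The half-edge at $t$ that is not in $\gamma$ is called \emph{free}. We write $t\sim t'$ if $t=t'$, or if their free half-edges are joined by a path that meets $\gamma$ only at its ends. The equivalence classes are called the \emph{classes} of $\gamma$. By planar duality,
\begin{equation}\label{eq:faces}
\begin{gathered}
t\sim t'\iff\text{the free half-edges are on the same side of $\gamma$, and}\\
\text{no face on that side is adjacent to both arcs of }\gamma\setminus\{t,t'\}.
\end{gathered}
\end{equation}
Put $\tau=e^{2\pi i/3}$, and label the half-edges at each vertex of degree three by $1,\tau,\tau^2$ counterclockwise. Let $\nu(t)$ be the label of the free one.

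\begin{lemma}\label{lem:theta}
Let $t\ne t'$, and let $\{t\sim t'\}$ be the event that they belong to the same class of a cycle of $\omega$. Then
\[
\E\big[\nu(t)\overline{\nu(t')};\,t\sim t'\big]=\E\big[\nu(t);\,t\sim t'\big]=0 .
\]
\end{lemma}

\begin{proof}
Fix a cycle $\gamma$ on which $t\sim t'$, and a path joining the free half-edges $e,e'$. Adding this path modulo two maps the even subgraphs containing $\gamma$ bijectively onto the subgraphs containing $\gamma$ whose odd vertices are $t,t'$. In the latter, $t$ and $t'$ are joined by three disjoint paths, one of which runs from $e$ to $e'$.

Thus both expectations are sums over such subgraphs, each counted three times, once for each choice of the distinguished path. The three paths have opposite cyclic orders at $t$ and $t'$. Hence $(\nu(t),\nu(t'))$ takes the values $(\nu_0\tau^j,\nu_0'\tau^{-j})$ for $j=0,1,2$, and both sums vanish.
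\end{proof}

\subsection{Cells and averaged increments}

For each edge of $\lambda\ZZ^2$, consider the rectangle of points within sup-distance $\lambda/4$ of it. Among the simple paths of $\delta\ZZ^2$ that cross it lengthwise with the fewest closed edges, choose one uniformly. We regard these choices as part of $\eta$. The union of the paths is the \emph{skeleton}. The components of its complement are the \emph{cells}. They are simply connected and have diameter at most $3\lambda$.

The part $G_c$ of $G_\eta$ in a cell $c$ is a graph drawn in a disc. It has $n_c$ half-edges ending on the boundary, called \emph{legs}, which come from the closed edges of the skeleton. Cells without legs play no role.

Let $z_c$ be the barycentre of $c$. For a site $v$, let $z(v)$ be the barycentre of its cluster if that cluster meets the skeleton. Otherwise put $z(v)=z_c$, where $c$ is the cell containing $v$. Thus $z$ is constant on clusters. Let $D_c$ be the diameter of the set of values of $z$ on $\bar c$.

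A vertex $t$ of $G$ is a triangle of $\T$. Given its free half-edge, list its sites counterclockwise as $v,v',w$, so that this half-edge crosses $vv'$. We call $w$ the \emph{apex}. Define the \emph{increment} and the \emph{conjugate increment} by
\[
\zeta(t):=z(v')-z(v),\qquad \xi(t):=\frac{2z(w)-z(v)-z(v')}{\sqrt3}.
\]
Expanding the three values of $z$ in powers of $\tau$ gives
\begin{equation}\label{eq:fourier}
\xi(t)+i\zeta(t)=A(t)\nu(t),\qquad \xi(t)-i\zeta(t)=B(t)\overline{\nu(t)},
\end{equation}
where $A(t)$ and $B(t)$ depend only on $\eta$.

We now average $\xi$ inside the cells. A \emph{trace} $\theta$ in $c$ is a family of disjoint paths in $G_c$ between legs; the paths are called \emph{threads}. Its weight $w(\theta)$ is the number of even subgraphs of $G_c$ that avoid $\theta$ and the legs. Cut $G_c$ at the vertices of $\theta$ and discard the edges of $\theta$. The components that contain a leg are called \emph{blocks}. A vertex of $\theta$ is \emph{attached} to a block if its free half-edge belongs to that block. The \emph{type} of $\theta$ consists of the pairing of the occupied legs and the partition of the other legs into blocks.

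For a block, take the sum of $\xi$ over the attached vertices, and average this sum with weights $w$ over all traces of the same type. Divide the result equally among the attached vertices, and call their shares $\bar\xi_\theta(t)$. At all other vertices put $\bar\xi_\theta(t)=0$. No averaging is needed for $\zeta$. Its sum over the vertices attached to a block equals the sum of the jumps of $z$ across the legs of the block, so it is determined by the type.

For a set $E$ of vertices on a cycle or path $\gamma$, put
\[
\Xi_\gamma(E):=\sum_c\sum_{t\in E\cap c}\bar\xi_{\gamma\cap c}(t),\qquad Z(E):=\sum_{t\in E}\zeta(t),\qquad X_\gamma(E):=(\Xi_\gamma(E),Z(E)).
\]
We omit the subscript when $\gamma$ is the whole cycle. Note that $Z(K)=0$ for every class $K$. For a square $S$, the notation $E\cap S$ stands for the vertices of $E$ in the cells with $z_c\in S$. Finally, let
\[
M_c:=n_c\Big(2n_cD_c+\max_{\theta\subset\omega}\sum_t|\bar\xi_\theta(t)|\Big).
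\]

\begin{lemma}\label{lem:cell}
Given $\eta$ and the set of occupied legs, $\|M_c\|_k\le C_kD_cn_c^6$ for every $k$.
\end{lemma}

By Lemma~\ref{lem:apriori}, it follows that the sum of $M_c$ over the cells of a square of side $\lambda$ has $L^k$ norm at most $C_k\lambda$.

\begin{proof}
Write $n=n_c$ and $D=D_c$. For a set $S$ of legs, let $\P_S$ be the law of the threads of a uniform subgraph of $G_c$ that occupies exactly these legs and has no odd vertex. Then $\P_S(\theta)=w(\theta)/w(\emptyset)$, and our averages are conditional expectations under $\P_S$ given the type.

We have $|\xi|\le2D$, and $\xi(t)=0$ unless a face at $t$ touches the boundary of the disc. By planarity, among the vertices of one thread attached to one block, a given face borders at most two free half-edges. So the issue is to count the attached vertices whose apex lies in a boundary face.

Fix a leg $e\in S$. Condition on all threads except the thread $\pi$ that starts at $e$, delete them, and keep the component of $e$. Its legs separate boundary faces $L_0,L_1,\dots$ on the left of $\pi$ and $R_0,R_1,\dots$ on the right, numbered in the direction of $\pi$. Give the sign $+$ to the former, $-$ to the latter, and fair signs to the inner faces. Then $\pi$ is the interface. The type is determined by the set of boundary faces that $\pi$ touches. The blocks on its right correspond to the pairs $R_a,R_b$ of consecutively touched faces. Let $N=N(e,i,a,b)$ be the number of vertices of $\pi$ that are attached to this block and have their apex in $L_i$; put $N=0$ if there is no such block. We claim that
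\begin{equation}\label{eq:apex}
\big\|\E_S[N\mid\text{type}]\big\|_k\le Ck .
\end{equation}

Explore $\pi$ from its beginning until it has touched both $L_i$ and $R_a$. Explore it from its end until it has touched both $L_i$ and $R_b$. All counted vertices lie between the two explored parts. Let $W$ and $W'$ be the unions of the faces on the right of these parts. We may assume that $W$ and $W'$ share no face and contain no $R_j$ with $a<j<b$, since otherwise $N=0$.

Let $A$ be the event that $\pi$ touches no such $R_j$, and let $p$ be its conditional probability. Off $A$ we have $N=0$, and on $A$ the type is determined by the exploration. Moreover, $\P_S(A,\,p\le s)\le s$. By Jensen's inequality, \eqref{eq:apex} therefore follows from
\begin{equation}\label{eq:plogp}
\E_S[N\mid\text{exploration}]\le p\,\big(3+2\log_2(1/p)\big).
\end{equation}

To prove \eqref{eq:plogp}, call a \emph{chain} a sequence of adjacent unexplored inner faces, possibly empty. Order the vertices $t$ of degree three along $\pa L_i$, and let $t^-,t^+$ be the edges before and after $t$. Suppose that $t$ is counted. Then no face is on the right of $\pi$ both before and after $t$. Thus a $-$ chain joins $W$ to $t^-$. A second $-$ chain joins $t^+$ to $W'$, and its faces are still unexplored when $\pi$ reaches $t$. Flipping all the signs that are unexplored at that moment shows that $t$ is counted with probability at most $\P(E_t)$, where
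\[
E_t:=\{\text{a $-$ chain joins $W$ to $t^-$, and a $+$ chain joins $t^+$ to $W'$}\}.
\]
By planarity, the events $E_t$ are disjoint.

Let $u(t)$ be the probability that a $-$ chain joins $W$ to $\pa L_i$ at or after $t^-$. Let $u'(t)$ be the probability that a $-$ chain joins $W'$ to $\pa L_i$ at or before $t^+$. Two such chains meet or are adjacent, and so they force $A$. By Harris' inequality, $u(t)u'(t)\le p$. By the same inequality, the union of the $E_t$ over $t_1\le t\le t_2$ has probability at most $u(t_1)u'(t_2)$. Hence each range of $t$ on which $u$ varies by a factor at most two contributes at most $2p$. The range where $u\le p$ contributes at most $p$. This proves \eqref{eq:plogp}.

Summing over $e,i,a,b$ gives $\|\sum_t|\bar\xi_\theta(t)|\|_k\le CkDn^4$ under $\P_S$. Whatever legs $\omega$ occupies, it contains a given trace $\theta$ with probability at most $w(\theta)/w(\emptyset)$. So the maximum over $\theta\subset\omega$ has $L^k$ norm at most $2^{n/k}CkDn^4$. It remains to replace $k$ by $k+n$.
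\end{proof}

\begin{proposition}\label{prop:L2}
Let $H$ be as above, and suppose that it contains the graphs $G_c$ for the cells $c$ in a family $\mathcal C$. Let $Y$ be either $\Xi+iZ$ or $\Xi-iZ$. For distinct $c,c'\in\mathcal C$,
\begin{equation}\label{eq:orth}
\E\sum_KY(K\cap c)\overline{Y(K\cap c')}=0,
\end{equation}
where the sum is over all classes of all cycles of $\omega$. If $t_0$ is a vertex outside $c$ and $K_0$ is its class, possibly empty, then
\begin{equation}\label{eq:CR}
\E\big[(\Xi+iZ)(K_0\cap c)\,\overline{\nu(t_0)}\big]=\E\big[(\Xi-iZ)(K_0\cap c)\,\nu(t_0)\big]=\E\, Z(K_0\cap c)=0 .
\end{equation}
Moreover,
\begin{equation}\label{eq:L2}
\E\sum_K\Big|\sum_{c\in\mathcal C}X(K\cap c)\Big|^2\le C\sum_{c\in\mathcal C}D_c^2n_c^{12}.
\end{equation}
The last bound also holds for a uniform subgraph with any prescribed set of odd vertices, if we sum over the components that are cycles. For finite $\mathcal C$, both \eqref{eq:orth} and \eqref{eq:L2} hold in $G_\eta$.
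\end{proposition}

\begin{proof}
The probability that $\gamma$ is a cycle of $\omega$ is proportional to the number of even subgraphs avoiding $\gamma$. This number is $w(\gamma\cap c)w(\gamma\cap c')$ times a factor that depends only on the two types and on the part of $\gamma$ outside the two cells. The same data determine which blocks contribute to a common class, and which contribute to $K_0$. Hence the expectations in \eqref{eq:orth} and \eqref{eq:CR} are unchanged when $\bar\xi$ is replaced by $\xi$. They then vanish by \eqref{eq:fourier} and Lemma~\ref{lem:theta}.

Now \eqref{eq:L2} follows from \eqref{eq:orth} and Lemma~\ref{lem:cell}. If odd vertices are prescribed, the probability that $\gamma$ is a component is either unchanged or zero. Finally, we may exhaust $G_\eta$ by finite graphs, since all its loops and faces are finite.
\end{proof}

For the cells in a union of squares of side $\lambda$, the mean of the right-hand side of \eqref{eq:L2} is at most $C$ times the area of that union.

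\section{Proof of Theorem \ref{thm:cardy}}

\subsection{A heuristic derivation}

The vertices of a class follow a simple closed chain of clusters. By \eqref{eq:L2}, the sum of $|\Xi(K)|^2$ per unit area is bounded. There are about $r^{-2}$ classes of diameter $r$ per unit area, so at most scales $\Xi(K)$ must be much smaller than $r$. Thus $\Xi$ behaves like an integral that vanishes on closed curves. Its value on an arc should depend only on the endpoints. The symmetries of the lattice then force $\Xi\approx\mu Z$ for some $\mu\in\C$, and \eqref{eq:CR} becomes the Cauchy--Riemann equations. These in turn give $\mu=i$. Since $\Xi-iZ$ satisfies \eqref{eq:orth}, its smallness at one scale passes to all larger scales. We now make this argument rigorous.

\subsection{Proof of Theorem \ref{thm:cardy} modulo technical lemmas}

A \emph{segment} $\alpha$ is a path along an interface loop, with either orientation, that begins and ends with an edge. It may be closed, in which case these two edges coincide. A vertex $t$ of $\alpha$ is \emph{exposed} if no cluster is adjacent to $\alpha$ on the right both before and after $t$. The set of exposed vertices is denoted by $\Ex\alpha$. The visits of different clusters do not interlace. Together with \eqref{eq:faces}, this gives two properties.
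\begin{itemize}
\item[(E1)] $Z(\Ex\alpha)$ is the difference of the values of $z$ at the last and first sites on the right of $\alpha$.
\item[(E2)] A set of consecutive elements of $\Ex\alpha$, or a proper subset of a class consisting of consecutive elements, equals $\Ex\alpha'$ for the segment $\alpha'$ that spans it.
\end{itemize}
We abbreviate $\Xi(\Ex\alpha)$ to $\Xi(\alpha)$.

For $I\subset[0,\infty)$, let $\mathcal E(I)$ be the mean, per unit area, of the sum of $|\Xi(K)|^2$ over the classes with $\diam K\in I$. By \eqref{eq:L2}, $\mathcal E$ is a measure of total mass at most $C$. We first work under the assumption that
\begin{equation}\label{eq:star}
\mathcal E([r,1/r])\to0\quad\text{as }\delta\to0,\qquad\text{for every }r>0 .
\end{equation}

Below, $o(1)$ means convergence to zero in probability as $\delta\to0$. The word \emph{uniformly} refers to all segments of loops of diameter at least $d$, for any fixed $d>0$. The next two lemmas are proved in Section~\ref{sec:tech}.

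\begin{lemma}\label{lem:shared}
Let $r\ge\lambda$. Consider the cells in a square of side $r$ from which four edge-disjoint interface segments go to distance $r$. The sum of $M_c$ over these cells has mean at most $Cr(\lambda/r)^c$.
\end{lemma}

\begin{lemma}\label{lem:linear}
Assume \eqref{eq:regime} and \eqref{eq:star}. Every sequence $\delta\to0$ has a subsequence for which there is $\mu\in\C$ such that, for every square $S$,
\[
(\Xi-\mu Z)(\Ex\alpha\cap S)=o(1)\qquad\text{uniformly in }\alpha .
\]
\end{lemma}

\begin{proposition}\label{prop:cardy}
Assume \eqref{eq:regime} and \eqref{eq:star}. Then the conclusion of Theorem~\ref{thm:cardy} holds, and $\mu=i$ in Lemma~\ref{lem:linear}.
\end{proposition}

\begin{proof}
Let $\Omega$ be a polygon with three marked boundary points, and let $A_0,A_1,A_2$ be the boundary arcs in counterclockwise order. We work on the event that the clusters near $\Omega$ have diameter at most $\lambda^{3/4}$. Close the open edges within distance $\sqrt\lambda$ of the marked points, and give fresh signs to the clusters affected. Let $H$ be the part of $G_\eta$ in $\Omega$, together with an outside vertex $t_0$ joined to it at the three marked points. The three arcs lie in distinct faces of $H$.

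Give the sign $-$ to the face of $A_k$ and $+$ to those of the other two arcs. Let the remaining faces keep their signs. This is the uniform even subgraph conditioned on the event, of probability $\frac14$, that $t_0$ is on a cycle with $\nu(t_0)=\tau^{-k}$. The exponent is negative because the arcs appear clockwise from $t_0$.

Let $K_k$ be the class of $t_0$. The faces between its consecutive vertices form the simple chain of $+$ faces from $A_{k+1}$ to $A_{k+2}$ that is closest to $A_k$. Let $\ell_k$ be a simple path of $\T$ along this chain, oriented to have $A_k$ on its left. Away from $\pa\Omega$, its closed edges are the edges $vv'$ of the triangles $t\in K_k$. Let $f_k^\delta(y)$ be the probability that $\ell_k$ separates $y$ from $A_k$.

Circuits of both signs occur at all scales by Lemma~\ref{lem:apriori}(ii). As in \cite{Smi01,Bef}, it follows that the $f^\delta_k$ converge uniformly, along a subsequence, to continuous functions $f_k$ on $\overline\Omega$. Furthermore, $f_k=0$ on $A_k$ and $f_k=1$ at the opposite marked point. We may assume that Lemma~\ref{lem:linear} holds along the same subsequence.

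Let $S$ be a square with $3S\subset\Omega$. We claim that
\begin{equation}\label{eq:limits}
\E\,Z(K_k\cap S)\to\oint_{\pa S}f_k\,dy,\qquad \E\,\Xi(K_k\cap S)\to\mu\oint_{\pa S}f_k\,dy .
\end{equation}

Choose a simple cycle $\Sigma$ in the skeleton that follows $\pa S$ within distance $2\lambda$. By \eqref{eq:L2}, we may replace the cells of $S$ by those inside $\Sigma$. The increments of $z$ sum to zero around the region that is inside $\Sigma$ and to the right of $\ell_k$. Hence $Z(K_k\cap S)$ is the sum of the increments of $z$ along the part of $\Sigma$ to the right of $\ell_k$, up to the edges common to $\Sigma$ and $\ell_k$.

Cut $\Sigma$ into arcs of diameter about $r$. On an arc that $\ell_k$ does not touch, the sum telescopes. On each arc, the total variation of $z$ has $L^2$ norm $O(r)$. By the one-arm bound, the touched arcs therefore contribute $O(r^c)$ in mean. Letting $\delta\to0$ and then $r\to0$ proves the first part of \eqref{eq:limits}.

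By (E2), $K_k\cap S$ is a disjoint union of at most $N(S)$ sets $\Ex\alpha\cap S$. Here the $\alpha$ are segments of interfaces in the plane, one for each passage of the cycle through $3S$. The trace of the cycle of $H$ in a cell can differ from that of the plane loop only if the cell is one of those in Lemma~\ref{lem:shared}. Thus Lemma~\ref{lem:linear} gives $(\Xi-\mu Z)(K_k\cap S)=o(1)$. This variable is bounded in $L^2$ by \eqref{eq:L2}, so its mean tends to zero. This proves \eqref{eq:limits}.

Put $F=\sum_k\tau^kf_k$. Combining \eqref{eq:CR} with \eqref{eq:limits}, we get
\[
(\mu+i)\oint_{\pa S}F\,dy=(\mu-i)\oint_{\pa S}\overline F\,dy=\oint_{\pa S}(f_0+f_1+f_2)\,dy=0 .
\]
By Morera's theorem, the real function $f_0+f_1+f_2$ is constant, and hence equal to one. So $F$ maps each arc $A_k$ into the side opposite to $\tau^k$ of the triangle with vertices $1,\tau,\tau^2$. Its boundary values wind once counterclockwise around this triangle. Therefore $\overline F$ is not holomorphic, which forces $\mu=i$. Then $F$ is holomorphic, and by the argument principle it is the conformal map onto the triangle.

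For $y\in A_{k+1}$, the value $f_k(y)$ is the limiting probability that a $+$ chain joins $A_{k+2}$ to the part of $A_{k+1}$ between $A_k$ and $y$. The signs in $H$ agree with the original ones outside a boundary layer of vanishing width. Hence the crossing event of a Jordan quadrilateral lies between two such events for nearby polygons. Continuity of the conformal modulus completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cardy}]
It remains to verify \eqref{eq:star}. The measure $\mathcal E$ has bounded mass, and the number of dyadic scales between $\lambda$ and $1$ tends to infinity. So there are scales $s=s(\delta)\in\lambda\mathbb N$, with $\lambda\ll s\ll1$, such that \eqref{eq:star} holds after rescaling by $1/s$. We work in the rescaled model. It suffices to prove that $\mathcal E([2,\infty))\to0$ there.

Put $Y=\Xi-iZ$ and let $S$ be the unit square. Apply \eqref{eq:orth} to a large union of translates of $S$, and subtract from both sides the classes contained in a single translate. Since $Y(K)=\Xi(K)$, this gives
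\[
\mathcal E([2,\infty))\le\E\sum_{K\not\subset S}|Y(K\cap S)|^2 .
\]
The classes of diameter less than $r$ in this sum lie within $2r$ of $\pa S$. By \eqref{eq:L2}, they contribute $O(r)$.

For the other classes, $Y(K\cap S)=o(1)$ uniformly, by (E2), Lemma~\ref{lem:linear} and Proposition~\ref{prop:cardy}. The maximum of these quantities has bounded moments by \eqref{eq:Vbound} and Lemma~\ref{lem:moments} below. The number of these classes also has bounded moments, outside the exponentially unlikely event that a cluster near $S$ has diameter more than $r/100$. Indeed, cut each loop near $S$ into parts of diameter at most $r/10$. Each class in question meets at least three parts, and classes on the same side of a loop do not interlace. So there are no more of them on each side than there are parts, and Lemma~\ref{lem:apriori}(iii) applies. Thus these classes contribute $o(1)$ in mean. Let $r\to0$.
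\end{proof}

\subsection{Proof of the technical lemmas}\label{sec:tech}

\begin{proof}[Proof of Lemma \ref{lem:shared}]
By H\"older's inequality and Lemma~\ref{lem:cell}, it suffices to show that for $\lambda\le r\le R$,
\begin{equation}\label{eq:four}
\P(\text{four interface segments cross an annulus with radii }r,R)\le C(r/R)^{1+c}.
\end{equation}
We prove this for fixed $R/r$, up to an error that vanishes as $r/\lambda\to\infty$. The general case follows by multiplying over concentric annuli and using Lemma~\ref{lem:apriori}(i).

Let $Q$ be a square of side $R/5$. Given the spins outside $2Q$, the number of $+$ components of $3Q$ that touch its boundary is a decreasing function of the other spins. Subtract it from its maximal value to get an increasing function $J\ge0$. Since $J$ is at most the number of $+$ components crossing $3Q\setminus2Q$, we have $\E J^2\le C$.

Place $c(R/r)^2$ translates $b_j$ of a square of side $2r$ in $Q$, with the $10b_j$ disjoint. Let $E_j$ be the event that a $+$ circuit in $3b_j$ surrounds $b_j$, and put $C_j=\mathbf 1_{E_j}-\P(E_j)$. Let $q_j$ be the probability that two distinct $+$ components of $3Q$ join $b_j$ to its boundary. Conditioning on $E_j$ increases the configuration. In a monotone coupling, it raises $J$ by at least one whenever there are two such components. Hence $q_j\le C\,\E[JC_j]+o(1)$.

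Reveal the spins outside $2Q$, and then explore the $+$ components touching the boundary of $3Q$. This determines $J$. Let $I_j$ indicate that the exploration reaches $5b_j$. Until it does, the conditional mean of $C_j$ is $o(1)$, even if we also reveal the other squares $3b_k$. Hence $\E[JC_j]=\E[JC_jI_j]+o(1)$, and $\E[C_jI_jC_kI_k]=o(1)$ for $j\ne k$. By the Cauchy--Schwarz inequality and the one-arm bound,
\[
\sum_jq_j\le C\Big(\sum_j\E I_j\Big)^{1/2}+o(1)\le C(R/r)^{1-c}+o(1).
\]
Four interface crossings imply that two distinct components of the same sign join $b_j$ to the boundary of $3Q$. Translation invariance now gives \eqref{eq:four}.
\end{proof}

The proof of Lemma~\ref{lem:linear} needs three auxiliary results: a moment bound, approximate additivity, and a gluing lemma.

Let $b$ be a square of side $r\ge20\lambda$. Its \emph{strands} are the interface segments that run inside $3b$ from boundary to boundary. Let $\Pi(b)$ be the sum of $M_c$ over the cells of $b$ visited by at least two strands. Put
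\[
V(b):=\Pi(b)+\sum_{\text{strands }\beta}\ \max_{\alpha\subset\beta}|X_\beta(\Ex\alpha\cap b)| .
\]
In a cell visited by only one strand, that strand determines the trace. Hence (E2) gives
\begin{equation}\label{eq:Vbound}
|X(\Ex\alpha\cap b)|\le CV(b)
\end{equation}
for every segment $\alpha$ of a loop that leaves $3b$. For the same reason, if a square $B$ is divided into equal squares $b$, then
\begin{equation}\label{eq:subadd}
V(B)\le C\sum_bV(b).
\end{equation}

\begin{lemma}\label{lem:moments}
For every $k$, we have $\|V(b)\|_k\le C_kr$.
\end{lemma}

\begin{proof}
Since $V(b)\le C\sum_cM_c$, the bound holds when $r/\lambda$ is bounded.

\emph{Step 1.} We show that $r^{-1}\max|X(\Ex\alpha\cap b)|$ is tight, where the maximum is over the segments with both ends outside $3b$. We may assume that the clusters meeting $3b$ have diameter less than $r/10$.

Given $\eta$, reveal the interfaces outside $3b$. Follow each strand from each of its ends until it reaches $2b$ or terminates, revealing the edges at the vertices passed. Let $n\le2N(b)$ be the number of explored pieces that reach $2b$. On the unrevealed edges, the configuration is uniform with prescribed odd vertices.

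Form a plane graph $H$ from the unrevealed edges by adding some of the $n$ pieces and joining their outer ends in pairs by disjoint arcs outside $3b$. There are at most $3^n$ such graphs. In each of them, our configuration together with the added edges is a uniform subgraph with prescribed odd vertices, conditioned on an event of probability at least $2^{-n}$. By \eqref{eq:L2}, the maximum of $r^{-1}|X(K\cap b)|$ over all these graphs and all their classes is tight.

Now fix $\alpha$ and a component $\Delta$ of $3b\setminus\alpha$. Take the strands of $\alpha$ that reach $2b$ and have $\Delta$ on their right. Joining them in cyclic order gives a cycle $\Gamma$ in one of the graphs $H$. Let $t\in\Ex\alpha\cap b$ lie on $\Gamma$, and let $K$ be its class in $\Gamma$.

Every $t'\in K$ is exposed in $\alpha$. Otherwise, its free half-edge lies in a region bounded by a cluster and the right side of a part of $\alpha$. Follow the path from $t'$ to $t$ until it first meets $\alpha$ again. It stays in that region and in $\Delta$, so it meets a strand of $\Gamma$, necessarily at $t$. Then $t$ is not exposed, a contradiction. Conversely, by \eqref{eq:faces}, $K$ contains all the exposed vertices on the same passage of $\alpha$ through $\frac74b$ as $t$.

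Thus $\Ex\alpha\cap b$ is a disjoint union of at most $N(b)$ sets $K\cap b$. Changing the curve with respect to which $X$ is computed costs at most $C\Pi(b)$, and $\Pi(b)/r$ is tight by Lemma~\ref{lem:shared}. This completes Step 1.

\emph{Step 2.} Fix $k>2$ and $R$. Let $v<\infty$ be the supremum of $\|V(b)\|_k/r$ over the squares with $20\lambda\le r\le R$. We claim that for every $\epsilon>0$ there is $T$, independent of $R$, such that
\begin{equation}\label{eq:weak}
\P\big(V(B)>(\epsilon v+T)r\big)\le\epsilon
\end{equation}
for every square $B$ of side $r\le R$.

Divide $B$ into $L^2$ squares $b$. For a segment $\alpha$, only boundedly many of the squares $3b$ contain an end of $\alpha$. Applying Step 1 to the others gives
\[
V(B)\le CN(B)\max_bV(b)+rW,
\]
where $W$ is tight for fixed $L$. Since $\|\max_bV(b)\|_k\le L^{2/k-1}vr$, a large enough $L$ gives \eqref{eq:weak}.

\emph{Step 3.} Divide $B$ into $K^2$ squares $b$. By \eqref{eq:subadd},
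\[
V(B)\le C\max_bV(b)+C\sum_{5b\cap5b'=\emptyset}\min\big(V(b),V(b')\big).
\]
Up to an event of exponentially small probability, $V(b)$ is determined by the configuration in $4b$. By Lemma~\ref{lem:apriori}(i) and \eqref{eq:weak}, each minimum has $L^k$ norm at most $(2\epsilon^{1/k}v+T+C)r/K$. Hence
\[
\|V(B)\|_k/r\le C\big(K^{2/k-1}+K^3\epsilon^{1/k}\big)v+CK^3(T+1).
\]
Choose $K$ and then $\epsilon$ so that the coefficient of $v$ is at most $\frac12$. Taking the supremum over $B$ bounds $v$ independently of $R$.
\end{proof}

From now on, all segments lie in a fixed bounded set, the \emph{window}. Fix $\kappa>0$ smaller than one tenth of the exponents $c\le1$ in \eqref{eq:four} and in the one-arm bound. Let $\mathcal G_r$ be the event that
\[
V(b)\le r^{1-\kappa}\quad\text{and}\quad N(b)\le r^{-\kappa}
\]
for all squares $b$ of the grid $r\ZZ^2$ near the window. For every $k$, this event fails with probability at most $C_kr^k$. On $\mathcal G_r$, a segment of diameter $O(r)$ of a large loop has $|\Xi(\alpha)|=O(r^{1-\kappa})$.

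\begin{lemma}\label{lem:add}
Assume \eqref{eq:regime} and \eqref{eq:star}. If a segment $\alpha$ is cut at an edge into $\alpha'$ and $\alpha''$, then $\Xi(\alpha)=\Xi(\alpha')+\Xi(\alpha'')+o(1)$ uniformly.
\end{lemma}

\begin{proof}
Let $\gamma$ be the loop containing $\alpha$. The clusters adjacent on the right to both $\alpha'$ and $\alpha''$ are nested. Call them $C_0,\dots,C_n$, starting from the one at the common edge. Let $\alpha_j$ be the part of $\alpha$ from the last visit of $C_j$ by $\alpha'$ to its first visit by $\alpha''$.

Consider the vertices that are exposed in $\alpha'$ or $\alpha''$ and lie between $C_{j-1}$ and $C_j$. By \eqref{eq:faces}, they form a class $K_j$ of $\gamma$. The other exposed vertices of $\alpha'$ and $\alpha''$ are exactly those of $\alpha$. Hence
\[
\Xi(\alpha')+\Xi(\alpha'')-\Xi(\alpha)=\sum_{j=1}^n\Xi(K_j).
\]
By (E2), a union of consecutive classes $K_j$ consists of the exposed vertices of two segments.

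Fix $r\ll a\ll d$ and work on $\mathcal G_r\cap\mathcal G_a$. The classes $K_j$ with $\diam\alpha_j\le a$ together contribute $O(a^{1-\kappa})$. So do those with $\diam(\gamma\setminus\alpha_{j-1})\le a$. For each remaining index $j$, with at most one exception, four interface segments go from $C_j$ to distance $a/3$.

Call a remaining class large if its diameter exceeds $r$, and small otherwise. Distinct large classes give disjoint segments of diameter at least $r/3$, so their number is tight. Each contributes $o(1)$ by \eqref{eq:star}.

The small classes form runs separated by large ones. For the same reason, a grid square $b$ of side $r$ meets at most $C(N(b)+1)$ runs. By \eqref{eq:Vbound}, the small classes contribute $O(r^{1-2\kappa})$ in $b$. Apart from boundedly many, the squares that they meet have four interface segments going from $10b$ to distance $a/4$. By \eqref{eq:four}, the mean number of such squares is at most $C(a)r^{c-1}$. Let $\delta$, $r$ and $a$ tend to zero in this order.
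\end{proof}

A closed segment has no exposed vertices. So if a loop is cut into boundedly many segments, their values of $\Xi$ sum to $o(1)$. We use this to compare segments that are sampled separately.

Let $\rho$ be small, and put $\varepsilon=\rho^A$ for a large constant $A\ge5$. A \emph{frame} is a convex polygon $P$ with two boundary points $p,q$ such that $|p-q|\ge\sqrt\rho$. A \emph{clean arc} in the frame is a segment $\alpha\subset P$, with $+$ on its left, that has the following properties.
\begin{itemize}
\item Its ends lie on $\pa P$, within $\varepsilon/10$ of $p$ and $q$.
\item The part before its last exit from $B(p,\varepsilon)$, and the part after its first entrance to $B(q,\varepsilon)$, have diameter at most $\rho$.
\end{itemize}
The remaining part $\alpha^\circ$ is its \emph{core}, and $\Xi_\alpha(\Ex\alpha^\circ)$ is its \emph{value}. By Lemma~\ref{lem:shared}, the value equals $\Xi(\alpha^\circ)+o(1)$. Given $k$, a number $g$ is \emph{likely} for the frame if, with probability at least $\rho^k$, there is a clean arc whose value is within $\rho$ of $g$.

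A \emph{ring} consists of at most four disjoint frames $(P_j,p_j,q_j)$ in the window, one of which has $|p_j-q_j|\ge1$, together with a corridor from each $q_j$ to $p_{j+1}$, cyclically. A corridor is a strip of width $\rho/C_0$ and length at most $C_0\rho$ around a polygonal line with at most three edges. It is attached at right angles to sides of the two frames, and is otherwise disjoint from the frames and from the other corridors. Here $C_0$ is an absolute constant.

\begin{lemma}\label{lem:glue}
Assume \eqref{eq:regime} and \eqref{eq:star}, and fix $k$. If $\rho$ and then $\delta$ are small enough, likely values $g_j$ for the frames of a ring satisfy $|\sum_jg_j|\le\rho^{3/4}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:apriori}(i), suitable arcs $\alpha_j$ exist in all the frames simultaneously with probability at least $\frac12\rho^{4k}$. We shall join them into a loop at a cost polynomial in $\rho$.

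Draw a curve as follows. It starts just outside $P_j$, to the right of $q_j$, and passes through $P_j$ along the circle of radius $\varepsilon/4$ about $q_j$. It then moves radially into the left half of the corridor and follows that half. It ends near $p_{j+1}$ in the same manner. Let $U$ be a neighbourhood of this curve whose width is a small multiple of the distance to $\{q_j,p_{j+1}\}$. By Lemma~\ref{lem:apriori}(ii) and FKG, applied to $O(\log(1/\rho))$ rectangles, a $+$ path follows the curve with probability at least $\rho^C$ in the model on $U$ with $-$ boundary conditions.

Given the arcs, let $U'$ be the component containing the corridor part of $U$ after the sites adjacent to the arcs are removed. Each arc separates its frame, so $U'$ is adjacent only to the $+$ sides of the arcs. By (M), whatever the spins outside $U'$, a $+$ path in $U'$ joins $\alpha_j$ to $\alpha_{j+1}$ with probability at least $\rho^C$. The same holds for a $-$ path on the right, in a disjoint set of sites.

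The values of the arcs do not depend on the spins in these sets, unless a cluster near a core has diameter at least $\varepsilon/10$. Hence the expected number of suitable tuples of arcs for which all the joining paths exist is at least $\rho^{C+4k}$. The number of tuples has a bounded second moment by Lemma~\ref{lem:apriori}(iii). So such a tuple exists with probability at least $c\rho^{2C+8k}$.

On this event, the interface that continues $\alpha_j$ is confined by the two joining paths and the end parts of $\alpha_j$ and $\alpha_{j+1}$. It therefore reaches the beginning of $\alpha_{j+1}$ within a set of diameter $O(\rho)$. We obtain a loop made of the cores and of at most four segments of diameter $O(\rho)$. Our lower bound on the probability exceeds the probability that $\mathcal G_\rho$ fails, and it does not depend on $\delta$. Thus Lemma~\ref{lem:add} gives $|\sum_jg_j|\le C\rho^{1-\kappa}+o(1)$.
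\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
By the symmetry between the signs, it suffices to consider segments with $+$ on their left. Write $\Delta\alpha$ for the difference between the last and first points of $\alpha$.

\emph{Step 1: likely values for thin frames.} Let $10\le|u|\le50$. Consider the rhombus with diagonal $[0,u]$ and angle $1/100$ at its tips. With probability at least $\rho^C$, a $+$ path and a $-$ path run along the two sides of the diagonal, inside the rhombus of half that angle, up to distance $\rho/2$ from the tips. An interface then runs between them.

On $\mathcal G_{\rho/2}$, this interface can be cut into at most $\rho^{-3}$ parts of diameter at most $\rho$. Consider lines orthogonal to $u$, spaced $3\varepsilon$ apart, at distances between $\rho$ and $2\rho$ from the tip $u$. There are more than $\rho^{-3}+1$ of them, so the first hitting times of two consecutive lines lie in the same part. Stop the interface at the second line, and argue in the same way at the other tip. We get a clean arc in the truncated rhombus.

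By Lemma~\ref{lem:moments}, we may assume that its value is at most $\rho^{-1/8}$ in modulus. There are polynomially many choices for the two lines, for the points $p,q$, and for the value up to $\rho$. Thus, for $k$ large, some truncation has a likely value $g(u)$ with $|g(u)|\le\rho^{-1/8}$. The same value is likely for its translates by $\lambda\ZZ^2$.

\emph{Step 2: a linear map.} The truncated rhombi along the sides of a triangle with angles at least $\pi/12$ form a ring. So for such a triangle,
\begin{equation}\label{eq:triangle}
g(u_1)+g(u_2)+g(u_3)=O(\rho^{3/4}),\qquad u_1+u_2+u_3=0 .
\end{equation}
Let $15\le|u|,|u'|\le25$, let the angle between $u$ and $u'$ be close to a right angle, and let $|e|\le1$. The triangles built on $(u+e,u')$ and on $(u,u'+e)$ have the same third side. Hence $g(u+e)-g(u)$ and $g(u'+e)-g(u')$ differ by $O(\rho^{3/4})$. Any two vectors $u$ are linked by boundedly many such steps, so this increment is independent of $u$ up to $O(\rho^{3/4})$.

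Summing it along a line shows that it is $O(|e|\rho^{-1/8}+\rho^{3/4})$. Define a real-linear map $M=M(\rho,\delta)$ by the increments for $e=\rho^{3/8}$ and $e=i\rho^{3/8}$. Summing along a staircase with these steps gives
\begin{equation}\label{eq:M}
g(u+w)-g(u)=Mw+O(\rho^{1/4})\qquad\text{for }|u|=20,\ |w|\le2 .
\end{equation}

\emph{Step 3: arcs in strips.} Fix $0<r<h\le1/10$. The vertical lines $\mathrm{Re}\,y\in h\ZZ$ cut the interfaces into arcs. We claim that, with probability tending to one as $\delta\to0$ and then $\rho\to0$,
\begin{equation}\label{eq:arcs}
\Xi(\alpha)=M\Delta\alpha+O(\rho^{1/4})\qquad\text{for all these arcs with }r\le\diam\alpha\le1 .
\end{equation}

Explore an arc from its starting edge until it reaches distance $s$. It then divides a half-disc into two parts, each of which sees only one of its signs. By (M), it returns within distance $s'$ of its start with conditional probability at most $C(s'/s)^c$. The mean number of arcs that reach distance $s$ is $O(s^{-2})$. Apply this at both ends of the arcs, with $(s,s')=(\rho/2,2\varepsilon)$ and with $(s,s')=(r/2,2\sqrt\rho)$. If $A$ is large, then with high probability each arc in \eqref{eq:arcs} is clean in a rectangular frame of width $h$ and height $4$.

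Polynomially many frames and approximate values suffice. So for large $k$, with high probability, the value of each arc is within $\rho$ of a likely value $g$ for its frame.

Let $p',q'$ be the points at distance $10\rho$ from $p,q$ along the outer normals, and put $w=q'-p'$. Take an equilateral triangle of side $20$, with a vertex at $p'$ and with successive sides $u_1,u_2,u_3$. Its axis through $p'$ is vertical if the arc crosses the strip, and horizontal if the arc returns to the same side. Choose its position and orientation so that the side $u_1$, translated to start at $q'$, and the side $u_3$, ending at $p'$, lie outside the strip and diverge from each other. The frame of the arc and the truncated rhombi along $u_1,\,u_2-w,\,u_3$ then form a ring. By Lemma~\ref{lem:glue}, \eqref{eq:triangle} and \eqref{eq:M},
\[
g=g(u_2)-g(u_2-w)+O(\rho^{3/4})=Mw+O(\rho^{1/4}).
\]
Lemma~\ref{lem:add} allows us to pass from the core to the arc. This proves \eqref{eq:arcs}.

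For $h=1/10$, arcs crossing a strip with slope close to $1$, or close to $-1$, exist with probability at least $c$. Their values of $\Xi$ are tight by Lemma~\ref{lem:moments}. So \eqref{eq:arcs} also shows that $M$ is bounded uniformly in $\rho$ and in small $\delta$.

\emph{Step 4: arbitrary segments.} Cut a segment $\alpha$ at the vertical lines. By Lemma~\ref{lem:apriori}(ii), with probability tending to one as $h\to0$, all the parts have diameter at most $\sqrt h$. The two end parts then contribute $O(h^{1/3})$ to $\Xi-M\Delta$.

Group the consecutive arcs of diameter less than $r$ into segments of diameter at most $2r$. Do this so that each group has diameter at least $r$, or is followed by a large arc or by the end part. On $\mathcal G_r$, each group contributes $O(r^{1-\kappa})$, and each grid square of side $r$ meets $O(r^{-\kappa})$ groups. By the one-arm bound, the mean number of grid squares that meet both a vertical line and a loop of diameter at least $d$ is at most $C(h)r^{c-1}$. So the groups contribute $O(r^{c-2\kappa})$ in probability.

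The number of large arcs is tight, and \eqref{eq:arcs} applies to each. Use Lemma~\ref{lem:add}, and let $\delta,\rho,r,h$ tend to zero in this order. Along a subsequence, we obtain a fixed real-linear map $M$ such that $\Xi(\alpha)=M\Delta\alpha+o(1)$ uniformly.

This relation determines $M$. The whole construction is invariant under rotation by $\pi/2$, so $M$ is multiplication by some $\mu\in\C$. By (E1), $(\Xi-\mu Z)(\Ex\alpha)=o(1)$ uniformly.

\emph{Step 5: restriction to a square.} Using (E2), split $\Ex\alpha$ greedily into the exposed sets of segments of diameter at most $r$. On $\mathcal G_r$, each grid square near $S$ meets $O(r^{-\kappa})$ of them. Those inside $S$ contribute $o(1)$ each, by Step 4. Those that meet $\pa S$ contribute $O(r^{1-\kappa})$ each, by \eqref{eq:Vbound}; here we align the grid with $S$. As in Step 4, the latter contribute $O(r^{c-2\kappa})$ in total. Let $r\to0$.
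\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:massive}}\label{sec:sle}

\subsection{Precompactness}

Stop $\gamma^\delta$ at a stopping time, and consider an annulus with radii $r<R$ whose inner circle meets the boundary of the slit domain. Take the components of its intersection with the slit domain that do not separate the tip from $b^\delta$. Each of them touches only one of the two boundary arcs. If the interface crosses such a component, then so does a path of the sign opposite to that arc. By (M) and Lemma~\ref{lem:apriori}(ii), this has conditional probability at most $C(r/R)^c$.

This is Condition~G2 of \cite{KS}, and it holds uniformly in $x\in(x_c,1]$. By \cite[Theorem~1.5 and Corollary~1.7]{KS}, the curves $\varphi^\delta(\gamma^\delta)$ are tight. Moreover, along subsequences they converge jointly with their driving functions to a Loewner curve and its driving function.

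\subsection{Identification of the limit}

Assume \eqref{eq:regime}. Map $(\Omega,a,b)$ to $(\HH,0,\infty)$, and let $\Gamma$ be the cross-cut corresponding to a semicircle of large radius $R$. A point $w\in\Gamma$ divides it into a left part $\Gamma_-$ and a right part $\Gamma_+$. Stop the interface when its image reaches radius $R/2$. Up to that time, the conditional probability that it hits $\Gamma_+$ before $\Gamma_-$ is a martingale.

\begin{lemma}\label{lem:slit}
Suppose that the slit domains, with their tips, converge in the Carath\'eodory sense. Then this conditional probability converges to Cardy's probability of a crossing from the $+$ boundary arc to $\Gamma_+$, in the limiting quadrilateral cut off by $\Gamma$.
\end{lemma}

\begin{proof}
Let $\psi$ map the quadrilateral onto $[0,L]\times[0,1]$, sending the $+$ arc to the left side and $\Gamma_+$ to the right side. Extend $\psi$ across $\Gamma_+$ by reflection. For $\epsilon\ll s\ll1$, the set
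\[
Q=\psi^{-1}\big([\epsilon,L+\epsilon]\times[s,1-s]\big)
\]
is a compact subset of the limiting slit domain. By Lemma~\ref{lem:apriori}(i) and Theorem~\ref{thm:cardy}, the probability of a $+$ crossing of $Q$ converges to Cardy's value for $Q$.

Reveal the lowest such crossing, and let $y$ be its left end. Consider the part of $\{2\epsilon<|\psi-\psi(y)|<s\}$ that lies above the crossing, between it and the $+$ arc. If the crossing is not connected to the $+$ arc, then a $-$ path traverses this region radially. The region is unexplored, its two long sides carry $+$ spins, and its radial extremal length is at least $c\log(s/\epsilon)$. As in the proof of \cite[Proposition~2.6]{KS}, the path must cross a Euclidean annulus of large modulus within such a region. By (M), the probability of this tends to zero with $\epsilon$.

If the crossing is connected to the $+$ arc, then the interface hits $\Gamma_+$ first. Letting $\epsilon$ and then $s$ tend to zero gives the required lower bound. The same argument with the signs exchanged gives a lower bound for hitting $\Gamma_-$ first. The two bounds sum to one.
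\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By compactness, the convergence in Lemma~\ref{lem:slit} is uniform over the slit domains. Hence Cardy's probability is a martingale for every subsequential limit.

Map the part of $\Omega$ cut off by $\Gamma$ onto $\HH$, sending one end of $\Gamma$ to infinity. Let $W_t$ be the driving function in these coordinates. Let $p_t$ and $q_t$ be the images of $w$ and of the other end of $\Gamma$ under the Loewner flow. The martingale is an affine function of
\[
\Phi\Big(\frac{W_t-q_t}{p_t-q_t}\Big),\qquad\text{where }\Phi'(s)=|s(1-s)|^{-2/3}.
\]
Since $\Phi$ is strictly monotone and $p_t,q_t$ are differentiable, $W$ is a continuous semimartingale. Let $A$ be its part of finite variation. It\^o's formula gives
\[
dA_t=\frac13\Big(\frac1{W_t-p_t}+\frac1{W_t-q_t}\Big)\big(d\langle W\rangle_t-6\,dt\big).
\]
Comparing two choices of $w$, we get $d\langle W\rangle_t=6\,dt$ and $dA_t=0$. So the stopped curve is $\SLE_6$ in the cut-off domain. By the locality of $\SLE_6$ \cite{LSW}, it is also a stopped $\SLE_6$ in $(\Omega,a,b)$, up to a time change. Letting $R\to\infty$ identifies the limit.
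\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:massive}]
Tightness was proved above. Given $m_n\to\infty$, choose $\delta_n$ so small that $m_n\delta_n\to0$ and that the law of $\varphi^{\delta_n}(\gamma^{\delta_n})$ with $x=x_c+m_n\delta_n$ is within $1/n$ of $P_{m_n}$ in the Prokhorov distance. This sequence satisfies \eqref{eq:regime}, so Theorem~\ref{thm:main} shows that $P_{m_n}$ converges to $\SLE_6$.
\end{proof}

\end{document}
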